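\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Td}{\mathbb{T}^d}
\newcommand{\pt}{\partial_t}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\hh}{\mathfrak{h}}
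\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dt}{\,\mathrm{d}t}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Control of Water Waves from Arbitrary Open Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that spatially periodic gravity-capillary water waves are locally exactly controllable, in every dimension and every positive time, by an exterior pressure supported in an arbitrary nonempty open set. The data may be taken in $H^{s+1/2}\times H^s$ for any $s>2+d/2$. For $d\ge2$, controllability was known, by a theorem of Zhu, for large $s$ and under the geometric control condition, without which the system linearized at rest may fail to be controllable. We use the pressure to give the surface a shape all of whose geodesics enter the control region, we control the high frequencies near this shape, and we return to rest by an iteration on solutions that are Gevrey in time.
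\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the gravity-capillary water wave system on $\Td=\R^d/2\pi\Z^d$, driven by an exterior pressure $P$. In the Zakharov / Craig--Sulem variables it reads
\begin{equation}\label{eq:ww}
\begin{cases}
\pt\eta=G(\eta)\psi,\\
\pt\psi=-g\eta+H(\eta)-\dfrac12|\nabla\psi|^2+\dfrac12\dfrac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{1+|\nabla\eta|^2}+P,
\end{cases}
\end{equation}
where $g\ge0$ and $H(\eta)=\dv\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$. The fluid occupies $\{-b<y<\eta(t,x)\}$, with $0<b<\infty$. If $\phi$ is the harmonic function in this domain with $\phi|_{y=\eta}=\psi$ and $\partial_y\phi|_{y=-b}=0$, then $G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla_x\phi)|_{y=\eta}$.

\begin{definition}\label{def:GCC}
An open set $\omega\subset\Td$ satisfies the \emph{geometric control condition for the surface} $\eta\in C^3(\Td)$ if every geodesic of the graph of $\eta$ passes over $\omega$ at some positive time.
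\end{definition}

Zhu~\cite{Zhu} proved that \eqref{eq:ww} is locally exactly controllable from $\omega$, for sufficiently regular data, when this condition holds for the flat surface. For $d\ge2$ this excludes, for instance, all small balls. We show that no condition on $\omega$ is needed.

\begin{theorem}\label{thm:main}
Let $d\ge1$, $s>2+d/2$, $T>0$, and let $\omega\subset\Td$ be any nonempty open set. For every $\varepsilon>0$ there is $\varepsilon_0>0$ with the following property. If $(\eta_i,\psi_i)\in H^{s+1/2}(\Td)\times H^s(\Td)$ satisfy
\[
\|(\eta_i,\psi_i)\|_{H^{s+1/2}\times H^s}<\varepsilon_0,\qquad\int_{\Td}\eta_i\,\dd x=0\qquad(i=0,1),
\]
then there exists $P\in C([0,T],H^s(\Td))$ such that
\begin{enumerate}
\item $P$ is real, $\supp P(t,\cdot)\subset\omega$ and $\|P(t,\cdot)\|_{H^s}\le\varepsilon$ for all $t\in[0,T]$;
\item the system \eqref{eq:ww} has a unique solution $(\eta,\psi)\in C([0,T],H^{s+1/2}\times H^s)$ with initial value $(\eta_0,\psi_0)$, and its value at time $T$ is $(\eta_1,\psi_1)$.
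\end{enumerate}
\end{theorem}

\begin{remark}
The hypothesis on the control region is optimal, since a continuous pressure supported in a set with empty interior vanishes. The range $s>2+d/2$ is that of the Cauchy theory of Alazard--Burq--Zuily~\cite{ABZ}.
\end{remark}

\begin{remark}
The result is a nonlinear effect. It is shown in~\cite[Appendix~A]{Zhu}, for $d=2$ and infinite depth, that the system linearized at rest is not exactly controllable when the geometric control condition fails. Our control passes through a fixed nonflat state, even for very small data, and we claim no bound on $P$ that is linear in the data. We also do not remove the smallness of the data: global controllability remains open.
\end{remark}

\begin{remark}
Adding a constant to $\psi$ preserves \eqref{eq:ww}. It is therefore enough that $(\eta_i,\nabla\psi_i)$ be small and that the means of $\psi_0$ and $\psi_1$ be close. If the means are arbitrary, as in the arXiv version of~\cite{Zhu}, the target is reached up to an additive constant in $\psi$, so that the surface and the velocity are still reached exactly. When $\omega\neq\Td$, no more is possible with solutions for which $(\eta,\nabla\psi)$ stays small, because $\pt\psi$ is then small outside $\omega$.
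\end{remark}

\begin{remark}
The theorem also holds for $b=\infty$. The depth enters at three places. In Lemma~\ref{lem:analytic} one flattens the domain by $y=z+\eta$, the left side of \eqref{eq:GB} vanishes, and in Proposition~\ref{prop:lin-gevrey} the factor $\tanh(b|k|)$ becomes $1$.
\end{remark}

The first controllability theorem for \eqref{eq:ww} is due to Alazard, Baldi and Han-Kwan~\cite{ABH}. It treats $d=1$, where every nonempty open set satisfies the geometric control condition. It was recently extended, still for $d=1$ and large $s$, to generic bottoms and to constant vorticity by Haus--Pasquali~\cite{HP}; hydroelastic waves are treated by Wan--Yang~\cite{WY}. To our knowledge, \cite{Zhu} has remained the best result for $d\ge2$.

Our proof is an instance of Coron's return method~\cite{Coron}. That a perturbation can restore observability from a small set was shown, for eigenfunctions of Schr\"odinger operators on the sphere, by Maci\`a~\cite{Macia}. Here the perturbation has to be produced, and then removed, by the control itself. We take the paralinearization of $G(\eta)$ and the symmetrizer from~\cite{AM,ABZ}. The high frequencies are treated by the Hilbert uniqueness method~\cite{Lions}, as in~\cite{ABH,Zhu}, but observability is proved with an escape function, in the manner of Doi~\cite{Doi}. Iterations on shrinking time intervals go back to Lebeau--Robbiano~\cite{LR}. For nonlinear parabolic problems they appear in~\cite{LTT,ACU}; see Marbach's survey~\cite{Marbach}. What is new here is the construction of the surface, an iteration for a quasi-linear system whose linear control problem loses infinitely many derivatives, and the way the two are joined.

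\subsection{Outline of Paper}
Section~\ref{sec:strategy} describes the proof. Section~\ref{sec:reform} puts the system in quasi-linear form and solves the Cauchy problem. Section~\ref{sec:gevrey} brings Gevrey solutions to rest. Section~\ref{sec:ref} constructs the reference trajectory, and Section~\ref{sec:high} controls the high frequencies near it. Section~\ref{sec:nonlinear} proves null controllability, from which Section~\ref{sec:end} deduces Theorem~\ref{thm:main}. Appendix~\ref{app:para} lists the rules of paradifferential calculus that we use.

\section{Strategy of Proof and Some Notations}\label{sec:strategy}

\subsection{Reduction to Null Controllability}
For $\mu\in\R$, let $X^\mu$ be the space of real pairs $(\eta,\psi)\in H^{\mu+1/2}\times H^\mu$ such that $\eta$ has mean zero, with norm $\|\cdot\|_\mu$. We set
\[
r=s-3/2,\qquad m=s+9/2,
\]
and denote by $\Pi_n$ the projection on the Fourier modes $|k|\le n$. We write \eqref{eq:ww} as
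\begin{equation}\label{eq:abstract}
\pt U=F(U)+f,\qquad U=(\eta,\psi),\quad f=(0,P),
\end{equation}
and we also allow general sources $f$. We split $F=A+N$, where
\[
A(\eta,\psi)=\big(|D|\tanh(b|D|)\psi,\ (\Delta-g)\eta\big)
\]
is the linear part. The group $e^{tA}$ is bounded on each $X^\mu$. Both $A-1$ and $A+\Pi_0$ are isomorphisms from $X^{\mu}$ onto $X^{\mu-3/2}$.

Fix an open ball $\omega'$ and $\chi\in C_c^\infty(\omega,[0,1])$ with $\chi=1$ on $\omega'$. A \emph{control} on a compact interval $I$ is a real function $P\in C(I,H^s)$ that is supported in $I\times\supp\chi$ and vanishes at both ends of $I$. The letters $c,C$ denote positive constants which may depend on $d,g,b,\chi$ and on the Sobolev indices. An unqualified ``small'' means smaller than such a constant.

\begin{theorem}\label{thm:null}
Let $s>2+d/2$, $0<T\le1$ and $\varepsilon>0$. There is $\varepsilon_0>0$ such that, whenever $\|U_0\|_s<\varepsilon_0$, there exist a control $P$ on $[0,T]$ with $\sup_t\|P\|_{H^s}\le\varepsilon$ and a small solution $U\in C([0,T],X^s)$ of \eqref{eq:ww} with $U(0)=U_0$ and $U(T)=0$.
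\end{theorem}

\subsection{Gevrey Solutions}
Controlling the frequency $k$ of the system linearized at rest costs at most $e^{C|k|}$. This mode oscillates in time at a frequency comparable to $|k|^{3/2}$. Hence a solution that is Gevrey of order $4/3$ \emph{in time} excites it only by an amount $e^{-c|k|^{9/8}}$, which absorbs the cost. We prove that this regularity is propagated by \eqref{eq:abstract}, and we apply the linear control on a sequence of shrinking intervals. It follows that every state produced from rest by a small Gevrey source, \emph{wherever that source is supported}, can be brought back to rest from $\omega$.

\subsection{Bending the Geodesics}
Suppose that $v\cdot\nabla\eta=\eta$ outside $\omega'$, for some constant vector $v$. Then the momentum $v\cdot\xi$ is monotone along the geodesics of the graph of $\eta$ as long as they stay away from $\omega'$. This leads to arbitrarily small surfaces for which $\omega'$ satisfies the geometric control condition. The construction is stable enough that such a surface is reached, at time $t_0=T/4$, by a controlled Gevrey trajectory $\bar U$ starting from rest.

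\subsection{High Frequencies}
Near $\bar U(t_0)$, all frequencies above some threshold can be controlled in a short time $\tau$, with constants whose dependence on $\tau$ is explicit. We leave the remaining finitely many modes free. Instead of a point, we aim at a finite dimensional family of Gevrey states, transverse to the high frequencies, each of which can be brought to rest. No unique continuation property along $\bar U$ is then required.

\section{Reformulation of Problem}\label{sec:reform}

Everything in this section holds for every $s>2+d/2$, and will also be applied with larger indices in place of $s$.

\subsection{Quasi-linear Form}
As usual, put
\[
J=\sqrt{1+|\nabla\eta|^2},\qquad B=J^{-2}(\nabla\eta\cdot\nabla\psi+G(\eta)\psi),\qquad V=\nabla\psi-B\nabla\eta .
\]

\begin{lemma}\label{lem:analytic}
Let $\mu>(d+1)/2$. Near the origin of $X^\mu$, the maps $U\mapsto(B,V)\in H^{\mu-1}$ and $U\mapsto F(U)\in X^{\mu-3/2}$ are analytic.
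\end{lemma}

\begin{proof}
The argument is classical, see~\cite{Lannes}. After the change of variable $y=z+(1+z/b)\eta$, the potential solves $\dv((\mathrm{Id}+Q)\nabla\phi)=0$ in $\Td\times{}]-b,0[$. It equals $\psi$ at the top, its conormal derivative vanishes at the bottom, and $G(\eta)\psi$ is its conormal derivative at the top. The matrix $Q$ is polynomial in $z$. Its coefficients vanish at $\eta=0$ and depend analytically on $\eta\in H^{\mu+1/2}$, with values in the algebra $H^{\mu-1/2}(\Td)$. Thus $Q$ is a small multiplier of $H^{\mu-1/2}$ of the strip. A Neumann series around the flat problem shows that $\nabla\phi\in H^{\mu-1/2}$ depends analytically on $U$. Taking traces gives the claim for $G(\eta)\psi$, $B$ and $V$. The claim for $F$ follows because the product maps $H^{\mu-1}\times H^{\mu-1}$ into $H^{\mu-3/2}$.
\end{proof}

The lemma applies to $\mu=s$ and to $\mu=r$. Set
\[
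\Psi(U)=F(U)+\Pi_0U .
\]
Since $\dd\Psi(0)=A+\Pi_0$, this is an analytic diffeomorphism near the origin, both from $X^s$ to $X^r$ and from $X^r$ to $X^{r-3/2}$. Note that $\dd F(U)\Pi_0=0$. Applying the invertible operator $\dd\Psi(U):X^r\to X^{r-3/2}$, we see that a small $U\in C(I,X^s)$ solves \eqref{eq:abstract} if and only if $W=\Psi(U)\in C(I,X^r)$ solves
\begin{equation}\label{eq:W}
\pt W=\dd F(U)W+\Pi_0F(U)+\dd\Psi(U)f .
\end{equation}
Here $\Pi_0F(U)=\Pi_0N(U)$ is quadratic in $U$.

\subsection{Paralinearization}
The dual metric of the graph of $\eta$ is
\[
\hh_\eta(x,\xi)=|\xi|^2-J^{-2}(\xi\cdot\nabla\eta)^2 .
\]
Let $M$ be the symmetric matrix with $M\xi\cdot\xi=J^{-1}\hh_\eta$, so that $\dd H(\eta)\zeta=\dv(M\nabla\zeta)$. Define the symbol $\ell$ by $T_\ell=-\dv T_M\nabla$. The following statement gathers Proposition~3.14 and the symmetrization of Section~4 in~\cite{ABZ}. It is written there on $\R^d$. As in~\cite{ABH,Zhu}, we use the periodic version, which has the same proof. The symbols are normalized as in~\cite[Section~3]{Zhu}.

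\begin{proposition}[Alazard--Burq--Zuily]\label{prop:ABZ}
Let $\eta$ be small in $H^{s+1/2}$. There are symbols $\lambda=\lambda^{(1)}+\lambda^{(0)}$, $p=p^{(1/2)}+p^{(-1/2)}$, $q$ and $\gamma=\gamma^{(3/2)}+\gamma^{(1/2)}$, whose terms are homogeneous in $\xi$ of the indicated degrees, with
\[
\lambda^{(1)}=J\hh_\eta^{1/2},\qquad p^{(1/2)}=J^{-1/2}\hh_\eta^{1/4},\qquad q=J^{1/2},\qquad\gamma^{(3/2)}=\hh_\eta^{3/4}.
\]
The lower order terms are linear in $\nabla^2\eta$, with coefficients smooth in $(\nabla\eta,\xi)$. Moreover:
\begin{enumerate}
\item $\|G(\eta)\psi-T_\lambda(\psi-T_B\eta)+T_V\cdot\nabla\eta\|_{H^{s+1/2}}\le C\|\psi\|_{H^s}$;
\item the operators $T_pT_\lambda-T_\gamma T_q$, $T_qT_\ell-T_\gamma T_p$, $T_\gamma-T_\gamma^*$ and $T_\lambda-T_\lambda^*$ are of order $0$, $1/2$, $0$ and $-1/2$ respectively, uniformly in $\eta$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:G-low}
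The operator $E=G(\eta)-T_\lambda$ is bounded from $H^r$ to $H^{r+1/2}$, uniformly for $\eta$ small in $H^{s+1/2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:analytic} with $\mu=s-1$, we have $\|(B,V)\|_{L^\infty}\le C\|\psi\|_{H^{s-1}}$. Hence, by Proposition~\ref{prop:ABZ}(1), $E$ is the sum of a bounded operator $H^s\to H^{s+1/2}$ and a bounded operator $H^{s-1}\to H^{s-1/2}$. For Littlewood--Paley blocks with $j\ge k$, this gives
\[
\|\Delta_jE\Delta_k\|_{L^2\to L^2}\le C\,2^{-j/2}\,2^{-(s-1)|j-k|}.
\]
Since $G(\eta)$ is symmetric, $E^*-E=T_\lambda-T_\lambda^*$ is of order $-1/2$. The same bound therefore holds for $j<k$. As $0<r<s-1$, Schur's test concludes.
\end{proof}

Define
\[
\cG(\zeta,\dot\psi)=(\zeta,\varphi),\quad\varphi=\dot\psi-T_B\zeta,\qquad
\cA=\begin{pmatrix}-T_V\cdot\nabla&T_\lambda\\-T_\ell&-T_V\cdot\nabla\end{pmatrix}.
\]
The next proposition is a linearized version of the difference estimates in~\cite[Section~6]{ABZ}.

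\begin{proposition}\label{prop:dF}
The operator $\dd F(U)-\cG^{-1}\cA\,\cG$ is bounded on $X^r$, uniformly for $U$ small in $X^s$.
\end{proposition}

\begin{proof}
Let $(\zeta,\dot\psi)\in X^r\subset H^{s-1}\times H^{s-3/2}$ have norm $1$, and let $(F_1',F_2')=\dd F(U)(\zeta,\dot\psi)$. The shape derivative formula $\dd_\eta(G(\eta)\psi)\zeta=-G(\eta)(B\zeta)-\dv(V\zeta)$, for which see~\cite[Section~2.3]{ABZ}, gives
\begin{align*}
F_1'&=G(\eta)(\dot\psi-B\zeta)-\dv(V\zeta),\\
F_2'&=-g\zeta+\dv(M\nabla\zeta)-V\cdot\nabla\dot\psi+BV\cdot\nabla\zeta+BF_1'.
\end{align*}
We first note that
\begin{equation}\label{eq:GB}
\|G(\eta)B+\dv V\|_{H^{s-1}}\le C .
\end{equation}
Indeed, $\partial_y\phi$ is harmonic, its trace on the surface is $B$, and $(\partial_y-\nabla\eta\cdot\nabla_x)\partial_y\phi=-\dv V$ there. It differs from the harmonic extension defining $G(\eta)B$ by a harmonic function that vanishes on the surface and has smooth Neumann data on the bottom. The elliptic estimate in the proof of Lemma~\ref{lem:analytic}, with $\mu=s$, yields \eqref{eq:GB}.

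The functions $B,V,\zeta$ lie in $H^{s-1}\subset W^{1,\infty}$. Modulo terms bounded in $H^{s-1}$, Lemma~\ref{lem:G-low} and Bony's decomposition give
\begin{align*}
G(\eta)(\dot\psi-B\zeta)&\equiv T_\lambda(\dot\psi-T_B\zeta-T_\zeta B)\equiv T_\lambda\varphi-T_\zeta T_\lambda B,\\
\dv(V\zeta)&\equiv T_V\cdot\nabla\zeta+T_\zeta\dv V .
\end{align*}
By \eqref{eq:GB} and Lemma~\ref{lem:G-low}, $T_\lambda B+\dv V\equiv0$. Thus $F_1'\equiv T_\lambda\varphi-T_V\cdot\nabla\zeta$.

Now work modulo terms bounded in $H^{s-3/2}$. Since $\nabla\dot\psi$, $\nabla\zeta$ and $F_1'$ are bounded in $H^{s-5/2}$, rule \eqref{eq:product} lets us replace $V$, $BV$ and $B$ by their paraproducts in $F_2'$. Also $T_{BV}\cdot\nabla\zeta\equiv T_V\cdot\nabla T_B\zeta$. Finally $(M-T_M)\nabla\zeta$ is bounded in $H^{s-1/2}$, because $M\in H^{s-1/2}$ and $\nabla\zeta\in H^{s-2}\subset L^\infty$. Hence $F_2'-T_BF_1'\equiv-T_\ell\zeta-T_V\cdot\nabla\varphi$.
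\end{proof}

\subsection{Symmetrization}
Let $\cH=\{z\in L^2(\Td,\C):\Re\int z=0\}$, with the real scalar product $\Re(\cdot,\cdot)_{L^2}$. A norm without subscript is the $L^2$ norm. With $\beta=\hh_\eta^{r/2}$, define
\[
S(U)(\zeta,\dot\psi)=T_\beta(T_p\zeta+iT_q\varphi)+i\Pi_0\varphi .
\]
Let $\cL(U)$ be the skew-adjoint part of $iT_\gamma+T_V\cdot\nabla$. It differs from this operator by a term of order $0$, and its range consists of functions of mean zero.

\begin{lemma}\label{lem:sym}
Let $U,U'$ be small in $X^s$.
\begin{enumerate}
\item For each $\mu$, the operators
\[
\cG:X^\mu\to X^\mu,\quad\cA:X^\mu\to X^{\mu-3/2},\quad S:X^\mu\to H^{\mu-r},\quad\cL:H^\mu\to H^{\mu-3/2}
\]
change by at most $C\|U-U'\|_r$ in norm when $U$ is replaced by $U'$.
\item $S(U)$ is an isomorphism from $X^r$ onto $\cH$, and from $X^{r-3/2}$ onto the closure of $\cH$ in $H^{-3/2}$.
\item $S(U)\dd F(U)+\cL(U)S(U)$ is uniformly bounded from $X^r$ to $\cH$.
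\end{enumerate}
\end{lemma}

\begin{proof}
The norm $\|U-U'\|_r$ controls the differences of the principal symbols in $L^\infty_x$. It controls those of the lower order symbols in $H^{s-3}_x\subset C_*^{-1}$. By Lemma~\ref{lem:analytic}, it controls those of $B$ and $V$ in $H^{s-5/2}\subset C_*^{-1/2}$. Thus (1) follows from rule (A1) of Appendix~\ref{app:para}. Statement (2) is clear for $U=0$, and follows in general from (1).

For (3), note that $\{\beta,\gamma^{(3/2)}\}=0$ and $\nabla\eta\in W^{3/2,\infty}$, so $[T_\beta,T_\gamma]$ is of order $r$. Since $V\in W^{1,\infty}$, the commutators of $T_V\cdot\nabla$ with $T_p$, $T_q$ and $T_\beta$ are of order $1/2$, $0$ and $r$. It remains to apply Propositions~\ref{prop:dF} and~\ref{prop:ABZ}(2).
\end{proof}

\subsection{Cauchy Problem}
A path $U$ on an interval $I\subset[0,1]$ is \emph{admissible} if $\sup_I\|U\|_s$ is small and $\|U(t)-U(t')\|_r\le|t-t'|$ for $t,t'\in I$.

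\begin{proposition}\label{prop:linear}
Let $U$ be admissible on $I$, and let $t'\in I$.
\begin{enumerate}
\item The equation $\pt y+\cL(U)y=0$ has a propagator which is unitary on $\cH$ and uniformly bounded on $H^\mu$ for $|\mu|\le3/2$.
\item For $Z_0\in X^r$ and $h\in L^1(I,X^r)$, the problem $\pt Z=\dd F(U)Z+h$, $Z(t')=Z_0$, has a unique solution in $L^\infty(I,X^r)$. It lies in $C(I,X^r)$, and
\begin{equation}\label{eq:energy}
\sup_I\|Z\|_r\le C\big(\|Z_0\|_r+\|h\|_{L^1(I,X^r)}\big).
\end{equation}
The function $z=S(U)Z$ satisfies
\begin{equation}\label{eq:z}
\pt z+\cL(U)z=R(t)z+S(U)h,\qquad\|R(t)\|_{\cH\to\cH}\le C .
\end{equation}
Existence and uniqueness persist if a bounded family of operators on $X^r$ is added to $\dd F(U)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $|\mu|\le3$, the operator $T_{\hh_\eta^{\mu/2}}+\Pi_0$ is an isomorphism $H^\mu\to L^2$. As in Lemma~\ref{lem:sym}, its commutator with $\pt+\cL(U)$ is of order $\mu$. Since $\cL(U)$ is skew-adjoint, we obtain a priori estimates in $H^\mu$ in both directions of time, for the equation and for its adjoint. The usual duality argument~\cite[Section~23.1]{Hormander} gives (1).

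By Lemma~\ref{lem:sym}, the equation for $Z$ is equivalent to \eqref{eq:z}, with $R=(\pt S+S\,\dd F(U)+\cL S)S^{-1}$ bounded. Duhamel's formula gives (2).
\end{proof}

\begin{proposition}\label{prop:cauchy}
Let $I=[t',t'']\subset[0,1]$.
\begin{enumerate}
\item If $f\in C(I,X^s)$ and $\epsilon=\|U_0\|_s+\sup_I\|f\|_s$ is small, then \eqref{eq:abstract} has a solution $U\in C(I,X^s)$ with $U(t')=U_0$ and $\sup_I\|U\|_s\le C\epsilon$.
\item Two small solutions $U,\bar U\in C(I,X^s)$, with small sources $f,\bar f$, satisfy
\[
\sup_I\|U-\bar U\|_r\le C\big(\|(U-\bar U)(t')\|_r+\|f-\bar f\|_{L^1(I,X^r)}\big).
\]
In particular, by continuity, a small solution is the only solution in $C(I,X^s)$ with its data.
\item If moreover $f=\bar f$ and $\bar U$ is small in $C(I,X^{s+3/2})$, then $\sup_I\|U-\bar U\|_s\le C\|(U-\bar U)(t')\|_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\cC$ be the set of paths $W$ with $\sup_I\|W\|_r\le C'\epsilon$ that are $C''\epsilon$-Lipschitz in $X^{r-3/2}$. It is convex and compact in $C(I,X^{r-3/2})$. For $W\in\cC$, the path $U=\Psi^{-1}(W)$ is admissible. Let $W'$ solve
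\[
\pt W'=\dd F(U)W'+\Pi_0N(U)+\dd\Psi(U)f,\qquad W'(t')=\Psi(U_0).
\]
By \eqref{eq:energy}, $W'\in\cC$ if we take first $C'$ large, then $C''$ large, then $\epsilon$ small.

If $W_k\to W$ in $\cC$, then $U_k\to U$ in $C(I,X^r)$. By Lemma~\ref{lem:analytic}, $\dd F(U_k)\to\dd F(U)$ uniformly as operators $X^r\to X^{r-3/2}$. Every limit point of $(W_k')$ therefore solves the equation for $W'$, and equals $W'$ by uniqueness. Schauder's theorem gives a fixed point. It lies in $C(I,X^r)$ and solves \eqref{eq:W}.

(2) The difference $w=U-\bar U$ satisfies
\[
\pt w=\dd F(U)w+\int_0^1\big(\dd F(U-\vartheta w)-\dd F(U)\big)w\,\dd\vartheta+f-\bar f .
\]
By Proposition~\ref{prop:dF} and Lemma~\ref{lem:sym}(1), the integrand is bounded in $X^r$ by $C\|w\|_r(1+\|w\|_s)$. We conclude by \eqref{eq:energy} and Gronwall's inequality.

(3) Let $\bar W=\Psi(\bar U)\in C(I,X^s)$. For any source $f$, equation \eqref{eq:W} is equivalent to the following equation for $Z=\Psi(U)-\bar W$:
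\begin{equation}\label{eq:Z}
\begin{aligned}
\pt Z&=\dd F(U)Z+\cK(U)+\dd\Psi(U)(f-\bar f),\\
\cK(U)&=\big(\dd F(U)-\dd F(\bar U)\big)(\bar W+\bar f)+\Pi_0\big(F(U)-F(\bar U)\big).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:analytic},
\begin{equation}\label{eq:K}
\|\cK(U)\|_r\le C\|U-\bar U\|_s\le C\|Z\|_r ,
\end{equation}
and we conclude as in (2).
\end{proof}

\section{Null Control of Gevrey Solutions}\label{sec:gevrey}

If $f\in C([0,1],X^m)$ is small, we denote by $U[f]\in C([0,1],X^m)$ the solution of \eqref{eq:abstract} that vanishes at $t=0$. Put $\sigma=4/3$. For a smooth function $u$ on an interval $I$, with values in a Banach space, define
\[
|u|_{\rho,I}=\sum_{j\ge0}\frac{\rho^j}{j!^\sigma}\sup_I\|\pt^ju\|.
\]
We write $|u|_{\rho,I,\mu}$ when the space is $X^\mu$. The set $I$ may be a single point, and the radius $\rho$ always lies in $[e^{-4},1]$. For sources we set
\[
[f]_{\rho,I}=|f|_{\rho,I,m}+|\pt f|_{\rho,I,m},\qquad[P]_{\rho,I}=[(0,P)]_{\rho,I}.
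\]
The aim of this section is the following result.

\begin{proposition}\label{prop:gevrey}
Let $0<T\le1$. There are $c_T,C_T>0$ with the following property. If $f\in C_c^\infty(]0,T/2[,X^m)$ and $[f]_{1/e,[0,1]}\le c_T$, then there is a control $P\in C([T/2,T],H^m)$ on $[T/2,T]$ such that
\[
\sup_t\|P\|_{H^m}\le C_T[f]_{1/e,[0,1]},\qquad U[f+(0,P)](T)=0 .
\]
\end{proposition}

By Leibniz's rule, the norms $|\cdot|_{\rho,I}$ are submultiplicative. Expanding $N$ in a power series, we get, when $|U|_{\rho,I,s+3/2}$ is small,
\begin{equation}\label{eq:alg}
|N(U)|_{\rho,I,s}\le C|U|_{\rho,I,s+3/2}^2,\qquad|\dd F(U)-A|_{\rho,I}\le C|U|_{\rho,I,s+3/2}.
\end{equation}
The last operator is regarded as a map $X^{s+3/2}\to X^s$. For $0<\tau\le1$ we also have
\begin{equation}\label{eq:cauchy-ineq}
|\pt u|_{\rho e^{-\tau},I}\le C\tau^{-\sigma}|u|_{\rho,I}.
\end{equation}
We fix a nonnegative $\theta_0\in C_c^\infty(]0,1[)$ of integral $1$ and of Gevrey order $5/4$. Thus
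\begin{equation}\label{eq:theta}
|\theta_0^{(j)}|\le C^{j+1}j!^{5/4},\qquad|\hat\theta_0(\Omega)|\le Ce^{-c|\Omega|^{4/5}}.
\end{equation}
The symbol $K_\tau$ stands for any quantity bounded by $\exp(C\tau^{-C})$. For example, $|\theta_0(\cdot/\tau)|_{1,\R}\le K_\tau$.

\subsection{Gevrey Estimates}
In this subsection $f\in C^\infty([0,1],X^m)$ vanishes near $t=0$, $\sup_t\|f\|_m$ is small, and $U=U[f]$. We write $U_j=\pt^jU$ and $f_j=\pt^jf$.

\begin{lemma}\label{lem:smooth}
We have $U\in C^\infty([0,1],X^{s+3})$.
\end{lemma}

\begin{proof}
Let $Y_i=C([0,1],X^{s+3i/2})$. We show by induction on $j\ge3$ that
\[
U_0,\dots,U_{j-2}\in Y_2,\qquad U_{j-1}\in Y_1,\qquad U_j\in Y_0 .
\]
For $j=3$ this follows from the equation, since $U\in Y_3$. Assume it for some $j$. Differentiating \eqref{eq:abstract} $j-1$ times and $j$ times gives
\[
\dd\Psi(U)U_{j-1}=U_j+h,\qquad\pt U_j=\dd F(U)U_j+j\,\dd^2F(U)[U_1,U_{j-1}]+h'.
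\]
Apart from $\Pi_0U_{j-1}$ and derivatives of $f$, the terms $h,h'$ involve only $U_0,\dots,U_{j-2}$. So $h,h'\in Y_1$. Substituting $U_{j-1}=\dd\Psi(U)^{-1}(U_j+h)$, we find
\[
\pt U_j=(\dd F(U)+D(t))U_j+h'',\qquad h''\in Y_1,
\]
where $D(t)=j\,\dd^2F(U)[U_1,\dd\Psi(U)^{-1}\,\cdot\,]$ is bounded on $X^s$ and on $X^{s+3/2}$. Also $U_j(0)=0$. Proposition~\ref{prop:linear} gives existence in $Y_1$ and uniqueness in $Y_0$, so $U_j\in Y_1$. It follows that $U_{j-1}\in Y_2$ and $U_{j+1}\in Y_0$.
\end{proof}

\begin{lemma}\label{lem:gevrey}
Let $I=[t',t'+\tau]\subset[0,1]$. If $\epsilon=|U|_{\rho,\{t'\},s+3/2}+[f]_{\rho,I}$ is small, then
\[
|U|_{\rho e^{-\tau},I,s+3/2}\le C\epsilon .
\]
The constants do not depend on $I$ or $\rho$.
\end{lemma}

\begin{proof}
Let $w_j=\rho^j/j!^\sigma$. Fix an integer $n$ and $t''\in I$, and put
\[
\{u\}_j=\sup_{t'\le t\le t''}e^{-j(t-t')}\|\pt^ju(t)\|,\qquad\{u\}=\sum_{j\le n}w_j\{u\}_j .
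\]
This norm is again submultiplicative, so the analogue of \eqref{eq:alg} holds for it. Let $\mathsf b=\{U\}$, measured in $X^{s+3/2}$, and $\mathsf a=\{\pt U\}$, measured in $X^s$. Suppose that $\mathsf b$ is small. Measured in $X^s$, we have $\{U\}\le\epsilon+2\mathsf a$, because $w_j\le w_{j-1}$. The identity $(A-1)U=\pt U-U-N(U)-f$ then gives
\begin{equation}\label{eq:ell}
\mathsf b\le C(\epsilon+\mathsf a+\mathsf b^2).
\end{equation}

Next,
\[
\pt U_{j+1}=\dd F(U)U_{j+1}+\sum_{i=1}^j\binom ji\,\pt^i\big(\dd F(U)\big)U_{j+1-i}+f_{j+1}.
\]
We apply \eqref{eq:energy} in $X^s$. Since $\int_{t'}^te^{(j+1)(t_*-t')}\dd t_*\le e\cdot e^{j(t-t')}/(j+1)$, we obtain
\[
\{\pt U\}_j\le C\|U_{j+1}(t')\|_s+C\sup_I\|f_{j+1}\|_s+\frac C{j+1}\sum_{i=1}^j\binom ji\{\dd F(U)\}_i\{U\}_{j+1-i},
\]
where the last factor is measured in $X^{s+3/2}$. For $1\le i\le j$ and $l=j+1-i$, we have $l\le\binom ji$. Hence
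\[
w_j\binom ji=\rho^{-1}l^\sigma\binom ji^{1-\sigma}w_iw_l\le\rho^{-1}(j+1)\,w_iw_l .
\]
Moreover $|\pt U|_{\rho,\{t'\},s}\le C\epsilon$, by the equation and \eqref{eq:alg}. Multiplying by $w_j$ and summing over $j\le n$, we get $\mathsf a\le C(\epsilon+\mathsf b^2)$.

With \eqref{eq:ell}, this gives $\mathsf b\le C(\epsilon+\mathsf b^2)$. By Lemma~\ref{lem:smooth}, $\mathsf b$ is a continuous function of $t''$, and $\mathsf b\le\epsilon$ for $t''=t'$. Thus $\mathsf b\le2C\epsilon$ for all $t''\in I$, uniformly in $n$.
\end{proof}

\subsection{Linear Control at Rest}
We use the spectral inequality of~\cite{JL}: for $n\ge1$, every $u$ with $\Pi_nu=u$ satisfies $\|u\|\le e^{Cn}\|u\|_{L^2(\omega')}$. Thus $\Pi_n\chi\Pi_n\ge e^{-2Cn}$ on the range of $\Pi_n$. For $|k|\le n$, the function $e_{k,n}=\chi\,(\Pi_n\chi\Pi_n)^{-1}e^{ik\cdot x}$ is supported in $\supp\chi$ and satisfies
\begin{equation}\label{eq:ekn}
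\Pi_ne_{k,n}=e^{ik\cdot x},\qquad\|e_{k,n}\|_{H^m}\le e^{Cn}.
\end{equation}

\begin{proposition}\label{prop:lin-gevrey}
Let $I$ be an interval of length $\tau\le1$. Let $h$ be smooth with values in $X^s$, compactly supported in the interior of $I$, with $|h|_{\rho,I,s}<\infty$. Then there is a control $P\in C^\infty(I,H^m)$, vanishing near both ends of $I$, such that
\begin{equation}\label{eq:moment}
\int_Ie^{-tA}\big(h+(0,P)\big)\dt=0,\qquad[P]_{\rho e^{-\tau},I}\le K_\tau|h|_{\rho,I,s}.
\end{equation}
\end{proposition}

\begin{proof}
Since $A$ and $h$ are real, it suffices to find a complex $P$ and take its real part. We may assume that $I=[0,\tau]$ and $|h|_{\rho,I,s}=1$.

\emph{Step 1: the moment problem.} Consider the indices $\iota=(k,\pm)$, $k\in\Z^d\setminus\{0\}$, together with $\iota=0$. For $\iota=(k,\pm)$, set $k_\iota=k$ and
\[
\Omega_\iota=\pm\sqrt{(g+|k|^2)|k|\tanh(b|k|)},\qquad u_\iota(\eta,\psi)=\hat\psi(k)+i\,\frac{g+|k|^2}{\Omega_\iota}\,\hat\eta(k).
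\]
For $\iota=0$, set $k_0=0$, $\Omega_0=0$ and $u_0(\eta,\psi)=\hat\psi(0)$. Then $u_\iota\circ A=i\Omega_\iota u_\iota$, and $|\Omega_\iota|$ is comparable to $|k_\iota|^{3/2}$. The identity in \eqref{eq:moment} is equivalent to
\[
\cM_\iota(P):=\int e^{-i\Omega_\iota t}\hat P(t,k_\iota)\dt=c_\iota:=-\int e^{-i\Omega_\iota t}u_\iota(h)\dt\quad\text{for all }\iota .
\]
Integration by parts gives $|c_\iota|\le Cj!^\sigma(\rho|\Omega_\iota|)^{-j}$ for every $j$. Choosing $j=\lfloor(\rho|\Omega_\iota|)^{1/\sigma}\rfloor$, we get
\[
|c_\iota|\le C\jp{k_\iota}^{2}\exp\big(-\sigma(\rho|\Omega_\iota|)^{1/\sigma}\big).
\]
Introduce the weight $\varpi_\iota=\exp\big(\sigma(\rho e^{-\tau/2}|\Omega_\iota|)^{1/\sigma}\big)$, which lies between $1$ and $e^{C|k_\iota|^{9/8}}$. Then
\begin{equation}\label{eq:data}
\sum_\iota\varpi_\iota|c_\iota|\le C\sum_k\jp k^2e^{-c\tau|k|^{9/8}}\le K_\tau .
\end{equation}

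\emph{Step 2: an almost biorthogonal family.} Let $\theta=\theta_0(\cdot/\tau)$. For $\iota\ne0$, the Gram matrix of $e^{\pm i\Omega_\iota t}$ in $L^2(\theta\dt)$ has least eigenvalue $\tau(1-|\hat\theta_0(2\tau\Omega_\iota)|)\ge c\tau^3$. So there is a combination $\Theta_\iota$ of $\theta e^{\pm i\Omega_\iota t}$, with coefficients $O(\tau^{-3})$, such that
\[
\int\Theta_\iota e^{-i\Omega_\iota t}\dt=1,\qquad\int\Theta_\iota e^{i\Omega_\iota t}\dt=0 .
\]
Put $\Theta_0=\theta/\tau$. For some $n_*\ge1$ to be chosen, set
\[
n_\iota=\max(n_*,2|k_\iota|),\qquad P_\iota(t,x)=\Theta_\iota(t)\,e_{k_\iota,n_\iota}(x).
\]
If $|k_{\iota'}|\le n_\iota$, then $\cM_{\iota'}(P_\iota)=\delta_{\iota\iota'}$. If $|k_{\iota'}|>n_\iota$, then $|\Omega_{\iota'}|\ge\sqrt2\,|\Omega_\iota|$, because $\Omega_\iota^2/|k_\iota|$ increases with $|k_\iota|$. In this case \eqref{eq:theta} and \eqref{eq:ekn} give
\[
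\varpi_{\iota'}|\cM_{\iota'}(P_\iota)|\le C\tau^{-3}\exp\big(C|k_{\iota'}|^{9/8}-c\tau^{4/5}|k_{\iota'}|^{6/5}\big).
\]
Since $6/5>9/8$, we can choose $n_*=C\tau^{-C}$ so that the sum of the right side over $|k_{\iota'}|>n_*$ is at most $1/2$. The matrix $(\cM_{\iota'}(P_\iota))$ is then within $1/2$ of the identity on the weighted space $\ell^1(\varpi)$. By \eqref{eq:data}, the moment problem has a solution $P=\sum x_\iota P_\iota$ with $\sum\varpi_\iota|x_\iota|\le K_\tau$.

\emph{Step 3: the cost.} We have $|e^{i\Omega t}|_{\rho,I}\le\exp(\sigma(\rho|\Omega|)^{1/\sigma})$. Therefore
\[
[P_\iota]_{\rho e^{-\tau},I}\le K_\tau\,e^{Cn_\iota}\exp\big(\sigma(\rho e^{-\tau}|\Omega_\iota|)^{1/\sigma}\big)\le K_\tau\,\varpi_\iota\,e^{C|k_\iota|-c\tau|k_\iota|^{9/8}}\le K_\tau\varpi_\iota .
\]
This proves the estimate in \eqref{eq:moment}. All the $P_\iota$ are supported in $\supp\theta\times\supp\chi$.
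\end{proof}

\subsection{Iterative Scheme}

\begin{proof}[Proof of Proposition~\ref{prop:gevrey}]
Let $\tau_j=3T/(\pi^2j^2)$ for $j\ge1$, so that $\sum\tau_j=T/2$. Put
\[
T_1=T/2,\quad T_{j+1}=T_j+\tau_j,\quad I_j=[T_j,T_{j+1}],\qquad\rho_1=e^{-2},\quad\rho_{j+1}=\rho_je^{-4\tau_j}\ge e^{-4}.
\]
We construct smooth controls $P^j$, compactly supported in the interior of $I_j$. Write
\[
U^j=U\big[f+(0,P^1+\dots+P^{j-1})\big],\qquad\epsilon_j=|U^j|_{\rho_j,\{T_j\},s+3/2}.
\]
By Lemma~\ref{lem:gevrey}, $\epsilon_1\le C[f]_{1/e,[0,1]}$.

Suppose that $U^j$ is defined. Abbreviate $\tau=\tau_j$, $\rho=\rho_j$, $I=I_j$, and assume that $K_\tau\epsilon_j$ is small. Lemma~\ref{lem:gevrey} gives $|U^j|_{\rho e^{-\tau},I,s+3/2}\le C\epsilon_j$. Let
\[
\vartheta(t)=\int_{(t-T_j)/\tau}^\infty\theta_0,
\]
which equals $1$ near $T_j$ and $0$ near $T_{j+1}$. Apply Proposition~\ref{prop:lin-gevrey} to $h=-\vartheta'U^j$. We obtain $P^j$ with $[P^j]_{\rho e^{-2\tau},I}\le K_\tau\epsilon_j$, and a function $Y$, vanishing near both ends of $I$, such that
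\[
\pt Y=AY-\vartheta'U^j+(0,P^j).
\]
This defines $U^{j+1}$, which coincides with $U^j$ near $T_j$. By Lemma~\ref{lem:gevrey}, $|U^{j+1}|_{\rho e^{-3\tau},I,s+3/2}\le K_\tau\epsilon_j$.

The error $E=U^{j+1}-\vartheta U^j-Y$ vanishes near $T_j$, equals $U^{j+1}$ near $T_{j+1}$, and solves
\[
\pt E=AE+\mathcal N,\qquad\mathcal N=N(U^{j+1})-\vartheta N(U^j).
\]
By \eqref{eq:alg}, $|\mathcal N|_{\rho e^{-3\tau},I,s}\le K_\tau\epsilon_j^2$. Duhamel's formula, applied to each time derivative, gives the same bound for $E$. The identity $(A-1)E=\pt E-E-\mathcal N$ and \eqref{eq:cauchy-ineq} then yield $|E|_{\rho e^{-4\tau},I,s+3/2}\le K_\tau\epsilon_j^2$.

In summary, there are constants $1\le K_j\le\exp(C_Tj^C)$ such that, as long as $\sup_{i\le j}K_i\epsilon_i$ is small,
\[
\epsilon_{j+1}\le K_j\epsilon_j^2,\qquad\sup_t\|P^j\|_{H^m}\le K_j\epsilon_j .
\]
Let $\Lambda=\exp\big(\sum_j2^{-j}\log K_j\big)<\infty$. By induction, $\epsilon_j\le(\Lambda\epsilon_1)^{2^{j-1}}$. Since $K_j\le\Lambda^{2^j}$, we get
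\[
K_j\epsilon_j\le(\Lambda^3\epsilon_1)^{2^{j-1}}.
\]
If $c_T$ is small enough, the construction therefore never stops, and $K_j\epsilon_j\to0$. The sum $P=\sum P^j$ is a control with the required bound. The continuous path $U[f+(0,P)]$ has norm at most $\epsilon_j$ in $X^{s+3/2}$ at time $T_j$, so it vanishes at time $T$.
\end{proof}

\section{Reference Trajectory}\label{sec:ref}

\subsection{Construction of the Surface}

\begin{lemma}\label{lem:profile}
There exist $v\in\Z^d\setminus\{0\}$ and $\Upsilon\in C^\infty(\Td,\R)$ such that
\begin{enumerate}
\item $v\cdot\nabla\Upsilon=\Upsilon$ in a neighborhood of $\Td\setminus\omega'$;
\item $\Upsilon$ is not constant on any straight line that avoids $\omega'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $0\le\chi_0\in C_c^\infty(\omega')$, not identically zero, and let $v=(1,L,\dots,L^{d-1})$ with $L$ an integer. Expanding $t/2\pi$ in base $L$ shows that every closed line $t\mapsto x+tv$ is $C/L$-dense in $\Td$. So for large $L$ each of these lines meets $\{\chi_0>0\}$, and
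\[
\bar\chi_0(x)=\frac1{2\pi}\int_0^{2\pi}\chi_0(x+tv)\dt>0 .
\]
The function $u=1-\chi_0/\bar\chi_0$ has mean zero on each such line. Hence
\[
w(x)=\frac1{2\pi}\int_0^{2\pi}t\,u(x+tv)\dt
\]
satisfies $v\cdot\nabla w=u$, and $u=1$ outside $\supp\chi_0$.

Let $k_1,\dots,k_{d-1}\in\Z^d$ be a basis of $v^\perp$. Define
\[
\Upsilon=\exp(w+\Lambda w_0),\qquad w_0(x)=\sum_{j=1}^{d-1}2^j\cos(k_j\cdot x),\qquad2\Lambda>\max w-\min w .
\]
Since $v\cdot\nabla w_0=0$, property (1) holds.

A line $x+t\xi$ that avoids $\omega'$ is not parallel to $v$. Let $j$ be the largest index with $k_j\cdot\xi\ne0$. In the trigonometric sum $w_0(x+t\xi)$, the component of frequency $|k_j\cdot\xi|$ has amplitude at least $2^j-\sum_{1\le i<j}2^i=2$. Averaging against this component shows that the sum is at uniform distance at least $1$ from every constant. Its oscillation is therefore at least $2$, and $w+\Lambda w_0$ is not constant on the line.
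\end{proof}

\begin{proposition}\label{prop:geometry}
There is $c_*>0$ with the following property. If $\tilde\eta\in C^3(\Td)$, $\|\nabla\tilde\eta-\nabla\Upsilon\|_{C^1}\le c_*$ and $0<\delta\le c_*$, then $\omega'$ satisfies the geometric control condition for the surface $\delta\tilde\eta$.
\end{proposition}

\begin{proof}
Suppose not. Then there are $\delta_j\to0$ and $\tilde\eta_j$, with $\nabla\tilde\eta_j\to\nabla\Upsilon$ in $C^1$, such that the Hamiltonian $\hh_j=\hh_{\delta_j\tilde\eta_j}$ has a forward orbit in the compact set $\{\hh_j=1,\ x\notin\omega'\}$. A weak limit of time averages along this orbit is a probability measure $\mm_j$ on that set, with
\begin{equation}\label{eq:inv}
\int\{\hh_j,u\}\,\dd\mm_j=0\quad\text{for all }u\in C^1(\Td\times\R^d).
\end{equation}
Along a subsequence, $\mm_j$ converges to a probability measure $\mm$ on $(\Td\setminus\omega')\times\mathbb S^{d-1}$. By \eqref{eq:inv}, $\mm$ is invariant under the flow $(x,\xi)\mapsto(x+t\xi,\xi)$.

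Now take $u=v\cdot\xi$ in \eqref{eq:inv} and divide by $\delta_j^2$:
\[
\int v\cdot\nabla_x\Big(\frac{(\xi\cdot\nabla\tilde\eta_j)^2}{1+\delta_j^2|\nabla\tilde\eta_j|^2}\Big)\dd\mm_j=0 .
\]
Passing to the limit and using Lemma~\ref{lem:profile}(1), we get
\[
0=\int v\cdot\nabla_x(\xi\cdot\nabla\Upsilon)^2\,\dd\mm=2\int(\xi\cdot\nabla\Upsilon)^2\,\dd\mm .
\]
The support of $\mm$ is nonempty and invariant. It therefore contains the lift of a line that avoids $\omega'$ and on which $\Upsilon$ is constant. This contradicts Lemma~\ref{lem:profile}(2).
\end{proof}

\subsection{Reaching the Surface}
From now on $0<T\le1$ is fixed and $t_0=T/4$.

\begin{proposition}\label{prop:ref}
There is a control $P^0\in C_c^\infty(]0,t_0[,H^m)$, with $[P^0]_{1/e,[0,1]}<\infty$, such that the following holds for all sufficiently small $\delta>0$. The solution $\bar U=(\bar\eta,\bar\psi)=U[(0,\delta P^0)]$ satisfies $\sup_t\|\bar U\|_m\le C_T\delta$, and $\omega'$ satisfies the geometric control condition for the surface $\bar\eta(t_0)$.
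\end{proposition}

\begin{proof}
Choose a real trigonometric polynomial $\Upsilon_1$ of mean zero with $\|\nabla\Upsilon_1-\nabla\Upsilon\|_{C^1}\le c_*/2$. Apply Proposition~\ref{prop:lin-gevrey} on $[0,t_0]$, with $\rho=1$, to
\[
h(t)=-t_0^{-1}\theta_0(t/t_0)\,e^{(t-t_0)A}(\Upsilon_1,0).
\]
We obtain $P^0$ such that $\int_0^{t_0}e^{(t_0-t)A}(0,P^0)\dt=(\Upsilon_1,0)$. The bound on $\bar U$ comes from Proposition~\ref{prop:cauchy}. By Duhamel's formula,
\[
\bar U(t_0)=\delta(\Upsilon_1,0)+O(\delta^2)\quad\text{in }X^{m-3/2}.
\]
For small $\delta$, Proposition~\ref{prop:geometry} applies to $\tilde\eta=\bar\eta(t_0)/\delta$.
\end{proof}

\section{High Frequency Linear Control}\label{sec:high}

We fix $\delta$ as in Proposition~\ref{prop:ref} and put $U_*=\bar U(t_0)$. In this section constants may depend on $U_*$, but not on $\tau$ or $n$. For $0<\tau\le T/4$ we write
\[
t_1=t_0+\tau,\qquad I=[t_0,t_1],\qquad\theta(t)=\theta_0((t-t_0)/\tau).
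\]
We look for pressures of the form $\chi\jp D^{-s}u$, with $u\in L^2(\Td,\R)$. By \eqref{eq:Z} and \eqref{eq:z}, they act through the operator
\[
\cB_Uu=S(U)\,\dd\Psi(U)\big(0,\chi\jp D^{-s}u\big)\in\cH .
\]
Set $\cB=\cB_{U_*}$. By Lemmas~\ref{lem:analytic} and~\ref{lem:sym},
\begin{equation}\label{eq:BU}
\|\cB_U-\cB\|\le C\|U-U_*\|_s .
\end{equation}
Let $\gamma_*$, $\beta_*$, $q_*$ be the values of $\gamma^{(3/2)}$, $\beta$, $q$ at $U_*$, and put
\[
\nu=\chi\,\gamma_*\beta_*q_*|\xi|^{-s}.
\]
This symbol is real, even in $\xi$, homogeneous of degree $0$, and positive over $\omega'$.

The inclusion $X^s\subset X^r$ is compact. So, by Lemma~\ref{lem:sym}(3), $\cB$ differs by a compact operator from $-\cL(U_*)\,iT_{\beta_*}T_{q_*}\chi\jp D^{-s}$, and hence from $T_\nu$. Consequently $y\mapsto\cB^*y-T_\nu\Re y$ is compact on $\cH$. For every $\epsilon>0$ we thus have
\begin{equation}\label{eq:compact}
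\|T_\nu\Re y\|^2\le2\|\cB^*y\|^2+\epsilon\|y\|^2+C_\epsilon\|y\|_{H^{-1/2}}^2 .
\end{equation}

\subsection{Observability}

\begin{lemma}\label{lem:escape}
There are $c_0>0$ and a smooth real symbol $a$, homogeneous of degree $-1/2$, such that $\{\gamma_*,a\}+\nu^2\ge2c_0$ for $\xi\ne0$.
\end{lemma}

\begin{proof}
On the compact set $\{\gamma_*=1\}$, the Hamiltonian flow $\Phi_t$ of $\gamma_*$ is the geodesic flow of the surface $\bar\eta(t_0)$, run at constant speed. By Proposition~\ref{prop:ref} and compactness, there is $L$ such that $\int_0^L\nu^2\circ\Phi_t\dt>0$ everywhere on this set. There the function
\[
a=\int_0^L(1-t/L)\,\nu^2\circ\Phi_t\dt
\]
is $C^1$ and satisfies $\{\gamma_*,a\}+\nu^2=L^{-1}\int_0^L\nu^2\circ\Phi_t\dt$. Extend $a$ homogeneously with degree $-1/2$, so that $\{\gamma_*,a\}$ has degree $0$. Then approximate it in $C^1$ on $\{|\xi|=1\}$ by a smooth function.
\end{proof}

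\begin{proposition}\label{prop:obs}
There are $c_1,\varrho_1>0$ such that, for every $\tau$, there is $n=n(\tau)$ with the following property. Let $U$ be admissible on $I$ with $\sup_I\|U-U_*\|_s\le\varrho_1$. Then every solution $y\in C(I,\cH)$ of $\pt y+\cL(U)y=0$ with $\Pi_ny(t_1)=0$ satisfies
\[
\int_I\theta\,\|\cB^*y\|^2\dt\ge c_1\tau\|y(t_1)\|^2 .
\]
\end{proposition}

\begin{proof}
By density we may assume that $y\in C(I,H^{3/2})$. Write $y=y^1+iy^2$ with $y^1,y^2$ real, and let
\[
\mathcal E=\varrho_1\|y\|^2+\|y\|\,\|y\|_{H^{-1/2}} .
\]
By the symbolic calculus, $[\cL(U),T_a]-T_{\{\gamma^{(3/2)},a\}}$ is of order $-1/2$. Replacing $\gamma^{(3/2)}$ by $\gamma_*$ changes the last operator by $O(\varrho_1)$ on $L^2$. Hence
\[
\frac{\dd}{\dd t}\Re(T_ay,y)=\Re([\cL(U),T_a]y,y)=\Re(T_{\{\gamma_*,a\}}y,y)+O(\mathcal E).
\]
Next, $\pt y^1=T_{\gamma^{(3/2)}}y^2$ and $\pt y^2=-T_{\gamma^{(3/2)}}y^1$, up to terms that are $O(\|y\|)$ in $H^{-1}$. With $a'=\nu^2/\gamma_*$, which has degree $-3/2$, this gives
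\[
\frac{\dd}{\dd t}(T_{a'}y^1,y^2)=\|T_\nu y^2\|^2-\|T_\nu y^1\|^2+O(\mathcal E).
\]
Let $\cQ=\Re(T_ay,y)+(T_{a'}y^1,y^2)$. Adding the two identities, we find
\[
\frac{\dd\cQ}{\dd t}=\Re(T_{\{\gamma_*,a\}+\nu^2}y,y)-2\|T_\nu y^1\|^2+O(\mathcal E).
\]
Apply Lemma~\ref{lem:escape}, G\aa rding's inequality, and \eqref{eq:compact} with $\epsilon=c_0/8$. For $\varrho_1$ sufficiently small, we get
\[
\frac{\dd\cQ}{\dd t}\ge\frac{c_0}2\|y\|^2-4\|\cB^*y\|^2-C\|y\|\,\|y\|_{H^{-1/2}} .
\]
We also have $|\cQ|\le C\|y\|\,\|y\|_{H^{-1/2}}$. By Proposition~\ref{prop:linear}, $\|y(t)\|=\|y(t_1)\|$ and $\|y(t)\|_{H^{-1/2}}\le Cn^{-1/2}\|y(t_1)\|$. Multiply by $\theta$ and integrate by parts. Since $\int\theta=\tau$ and $\int|\theta'|\le C$, we obtain
\[
\frac{c_0\tau}2\|y(t_1)\|^2\le4\int_I\theta\,\|\cB^*y\|^2\dt+Cn^{-1/2}\|y(t_1)\|^2 .
\]
It suffices to take $n$ larger than a suitable multiple of $\tau^{-2}$.
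\end{proof}

\subsection{Hilbert Uniqueness Method}

\begin{proposition}\label{prop:HUM}
After decreasing $\varrho_1$, there is $C_1$ such that the following holds for $\tau\le\varrho_1$, $n=n(\tau)$ and $U$ as in Proposition~\ref{prop:obs}. For each $z_1\in\cH$, there is a unique solution $y\in C(I,\cH)$ of $\pt y+\cL(U)y=0$, with $\Pi_ny(t_1)=0$, such that the control
\begin{equation}\label{eq:HUMcontrol}
P=\theta\,\chi\jp D^{-s}\cB^*y
\end{equation}
and the solution of $\pt Z=\dd F(U)Z+\dd\Psi(U)(0,P)$, $Z(t_0)=0$, satisfy
\[
(1-\Pi_n)\big(S(U(t_1))Z(t_1)-z_1\big)=0 .
\]
Moreover,
\[
\tau\|y(t_1)\|+\tau\sup_I\|P\|_{H^s}+\sup_I\|Z\|_r\le C_1\|z_1\| .
\]
\end{proposition}

\begin{proof}
Let $y_1\in(1-\Pi_n)\cH$. Let $y$ be the solution with $y(t_1)=y_1$, and define $P$, $Z$ and $z=S(U)Z$ accordingly. By \eqref{eq:energy},
\[
\tau\sup_I\|P\|_{H^s}+\sup_I\|Z\|_r\le C\tau\|y_1\| .
\]
By \eqref{eq:z}, \eqref{eq:BU} and Proposition~\ref{prop:obs},
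\[
\Re(z(t_1),y_1)=\int_I\Re\big(Rz+\theta\,\cB_U\cB^*y,\,y\big)\dt\ge\big(c_1-C\tau-C\varrho_1\big)\tau\|y_1\|^2 .
\]
If $\varrho_1$ is small enough, the bounded operator $y_1\mapsto(1-\Pi_n)z(t_1)$ is thus coercive on $(1-\Pi_n)\cH$, with constant $c_1\tau/2$. The Lax--Milgram theorem concludes.
\end{proof}

\section{Nonlinear Control}\label{sec:nonlinear}

We now prove Theorem~\ref{thm:null}. Let $\bar f=(0,\delta P^0)$. We take $\delta$ so small that Proposition~\ref{prop:ref} applies and $[\bar f]_{1/e,[0,1]}+\delta\le c_T$. Put $\bar W=\Psi(\bar U)$.

\subsection{A Family of Targets}

\begin{lemma}\label{lem:targets}
Let $\tau\le T/4$, $n$ and $\kappa>0$ be given. There are $\varrho_2>0$ and a continuous map $\alpha\mapsto U_\alpha\in X^s$, defined for $\alpha\in\Pi_n\cH$ with $\|\alpha\|\le\varrho_2$, such that
\begin{enumerate}
\item each $U_\alpha$ is steered to $0$ by a control on $[t_1,T]$ of size at most $C_T\delta$ in $H^s$, along a small solution, where $C_T$ does not depend on $\delta$;
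\item $\big\|S(\bar U(t_1))\big(\Psi(U_\alpha)-\bar W(t_1)\big)-\alpha\big\|\le\kappa\|\alpha\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $D=S(\bar U(t_1))\,\dd\Psi(\bar U(t_1))$ is an isomorphism from $X^s$ onto $\cH$. Since $\Pi_n\cH$ is finite dimensional and $X^m$ is dense in $X^s$, there is a linear map $\mathbf j:\Pi_n\cH\to X^m$ with $\|D\mathbf j\alpha-\alpha\|\le\kappa\|\alpha\|/3$. For $0<\epsilon<\tau$, set
\[
f_\alpha(t)=\bar f(t)+\epsilon^{-1}\theta_0\Big(\frac{t-t_1+\epsilon}\epsilon\Big)\mathbf j\alpha,\qquad U_\alpha=U[f_\alpha](t_1).
\]
Once $\epsilon$ is fixed, we have $[f_\alpha-\bar f]_{1/e,[0,1]}\le\delta$ for $\varrho_2$ small. Proposition~\ref{prop:gevrey} then applies to $f_\alpha$. Since $f_\alpha$ vanishes on $[t_1,T]$, this proves (1).

Proposition~\ref{prop:cauchy}(2), with $s+3$ in place of $s$, gives
\[
\sup_t\|U[f_\alpha]-U[f_{\alpha'}]\|_{s+3/2}\le C\|\mathbf j(\alpha-\alpha')\|_{s+3/2},
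\]
with $C$ independent of $\epsilon$. This proves continuity. Moreover $U[f_\alpha]=\bar U$ up to time $t_1-\epsilon$, so
\[
\|U_\alpha-\bar U(t_1)-\mathbf j\alpha\|_s\le\int_{t_1-\epsilon}^{t_1}\|F(U[f_\alpha])-F(\bar U)\|_s\dt\le C\epsilon\|\mathbf j\alpha\|_{s+3/2}.
\]
By Taylor's formula for $\Psi$, the left side of (2) is at most $(\kappa/3+C_{\mathbf j}\epsilon+C_{\mathbf j}\|\alpha\|)\|\alpha\|$. We choose $\epsilon$ small, and then $\varrho_2$ small.
\end{proof}

\subsection{Fixed Point}

\begin{proof}[Proof of Theorem~\ref{thm:null}]
Decrease $\delta$ so that $\delta P^0$ and the controls in Lemma~\ref{lem:targets}(1) have size at most $\varepsilon$ in $H^s$. The remaining parameters will be chosen in the following order: $\tau$ and $\kappa$; then $n=n(\tau)$ and the family $(U_\alpha)$; then $\varrho\le\varrho_2$; and finally $\varepsilon_0$. The constants $C,C_2$ below depend on none of them. We require that $\tau\le\min(\varrho_1,T/4)$ and $\sup_I\|\bar U-U_*\|_s\le\varrho_1/2$.

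\emph{Step 1: the interval $[0,t_0]$.} Starting from $U_0$, we apply the control $\delta P^0$. By Proposition~\ref{prop:cauchy}(3), the resulting state $U^\flat$ at time $t_0$ satisfies
\[
Z_0:=\Psi(U^\flat)-\bar W(t_0),\qquad\|Z_0\|_r\le C\varepsilon_0 .
\]

\emph{Step 2: the interval $I$.} Here $\bar f=0$. Let $\cC$ be the set of pairs $(Z,\alpha)\in C(I,X^{r-3/2})\times\Pi_n\cH$ such that
\[
\sup_I\|Z\|_r\le\varrho,\qquad\|Z(t)-Z(t')\|_{r-3/2}\le\varrho^{1/2}|t-t'|,\qquad\|\alpha\|\le\varrho .
\]
It is convex and compact. For $(Z,\alpha)\in\cC$ and $\varrho$ small, the path $U=\Psi^{-1}(\bar W+Z)$ is admissible and stays within $\varrho_1$ of $U_*$ in $X^s$. Put
\[
S_1=S(U(t_1)),\qquad z_\alpha=S_1\big(\Psi(U_\alpha)-\bar W(t_1)\big)-\alpha .
\]
By Lemmas~\ref{lem:targets}(2) and~\ref{lem:sym}(1), $\|z_\alpha\|\le(\kappa+C\varrho)\varrho$.

We define $Z'$ and a control $P$ of the form \eqref{eq:HUMcontrol} by
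\begin{equation}\label{eq:fp}
\begin{gathered}
\pt Z'=\dd F(U)Z'+\cK(U)+\dd\Psi(U)(0,P),\qquad Z'(t_0)=Z_0,\\
(1-\Pi_n)\big(S_1Z'(t_1)-z_\alpha\big)=0,
\end{gathered}
\end{equation}
and we set $\alpha'=\Pi_n(S_1Z'(t_1)-z_\alpha)$. To solve \eqref{eq:fp}, let $Z''$ be the solution of its first line with $P=0$. By \eqref{eq:energy} and \eqref{eq:K}, $\sup_I\|Z''\|_r\le C(\|Z_0\|_r+\tau\varrho)$. Then apply Proposition~\ref{prop:HUM} with $z_1=z_\alpha-S_1Z''(t_1)$. This shows that \eqref{eq:fp} has a unique solution of the required form, and that
\[
\sup_I\|Z'\|_r+\|\alpha'\|+\tau\sup_I\|P\|_{H^s}\le C_2\big(\|Z_0\|_r+(\tau+\kappa+\varrho)\varrho\big).
\]
Choose $\tau,\kappa,\varrho\le1/(4C_2)$, and $\varepsilon_0$ so that $\|Z_0\|_r\le\varrho/(4C_2)$. The right side is then at most $\varrho$. The equation gives $\|\pt Z'\|_{r-3/2}\le C\varrho/\tau$. We take $\varrho$ so small that $C\varrho/\tau\le\varrho^{1/2}$ and $\varrho/\tau\le\varepsilon$. Then $(Z',\alpha')\in\cC$.

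The map $(Z,\alpha)\mapsto(Z',\alpha')$ is continuous. Indeed, suppose that $(Z_k,\alpha_k)\to(Z,\alpha)$ in $\cC$. Then $U_k\to U$ in $C(I,X^r)$. By Lemmas~\ref{lem:analytic} and~\ref{lem:sym}, we have, uniformly in time:
\begin{itemize}
\item $\dd F(U_k)\to\dd F(U)$ and $\dd\Psi(U_k)\to\dd\Psi(U)$ as operators $X^r\to X^{r-3/2}$;
\item $\cK(U_k)\to\cK(U)$ in $X^{r-3/2}$;
\item $S(U_k)\to S(U)$ as operators $X^r\to\cH$, and $\cL(U_k)\to\cL(U)$ as operators $L^2\to H^{-3/2}$.
\end{itemize}
The functions $y_k$ in \eqref{eq:HUMcontrol} are bounded in $\cH$ and equicontinuous in $H^{-3/2}$. Along a subsequence, $y_k(t)$ therefore converges weakly in $\cH$ for every $t$, and $(Z_k',\alpha_k')$ converges in $\cC$. The limits satisfy all the conditions that define $y$, $Z'$ and $\alpha'$. By uniqueness, the whole sequence $(Z_k',\alpha_k')$ converges to $(Z',\alpha')$.

Schauder's theorem gives a fixed point $(Z,\alpha)$, and $Z\in C(I,X^r)$ by Proposition~\ref{prop:linear}. By \eqref{eq:Z}, the path $U\in C(I,X^s)$ solves \eqref{eq:ww} with the control $P$, and $U(t_0)=U^\flat$. At the final time, $S_1Z(t_1)=z_\alpha+\alpha$. This means that $\Psi(U(t_1))=\Psi(U_\alpha)$, that is, $U(t_1)=U_\alpha$.

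\emph{Step 3: the interval $[t_1,T]$.} We steer $U_\alpha$ to $0$ by Lemma~\ref{lem:targets}(1). The three controls vanish at the ends of their intervals. Together they form a control on $[0,T]$ of size at most $\varepsilon$.
\end{proof}

\section{Theorem~\ref{thm:null} Implies Theorem~\ref{thm:main}}\label{sec:end}

The system \eqref{eq:ww} is invariant under
\[
(\eta,\psi,P)(t)\mapsto(\eta,-\psi,P)(T-t).
\]
We may assume that $\varepsilon$ is small. Let $T'=\min(1,T/2)$, and apply Theorem~\ref{thm:null} in time $T'$ to $(\eta_0,\psi_0)$ and to $(\eta_1,-\psi_1)$. Follow the first solution on $[0,T']$, stay at rest on $[T',T-T']$, and follow the reversal of the second solution on $[T-T',T]$. The resulting pressure is continuous with values in $H^s$, is supported in $\supp\chi\subset\omega$, and has size at most $\varepsilon$. The resulting solution goes from $(\eta_0,\psi_0)$ to $(\eta_1,\psi_1)$. It is unique by Proposition~\ref{prop:cauchy}(2). \qed

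\appendix

\section{Paradifferential Calculus}\label{app:para}

We use the periodic quantization of~\cite[Appendix~B]{Zhu}. The operator $T_a$ annihilates constants, and its range consists of functions of mean zero. It coincides with $a(D)$ on such functions when $a$ does not depend on $x$. It preserves real functions when $a$ is real and even in $\xi$.

Let $\Gamma^\mu_\rho$ be the class of symbols that are homogeneous of degree $\mu$ and smooth in $\xi\ne0$, and whose $\xi$-derivatives are bounded, for $|\xi|=1$, in $W^{\rho,\infty}_x$ if $\rho\ge0$ and in the Zygmund space $C_*^\rho$ if $\rho<0$. An operator is of order $\mu$ if it maps $H^{\mu'}$ to $H^{\mu'-\mu}$ for every $\mu'$. The following rules can be found in~\cite{Metivier}, \cite[Section~3.1]{ABZ} and~\cite[Section~2]{ABZ2}. All operator norms are controlled by finitely many seminorms of the symbols.

\begin{enumerate}
\item[(A1)] If $a\in\Gamma^\mu_\rho$ with $\rho\le0$, then $T_a$ is of order $\mu-\rho$.

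\item[(A2)] If $a\in\Gamma^\mu_\rho$ and $a'\in\Gamma^{\mu'}_\rho$ with $\rho>0$, then
\[
T_aT_{a'}-\sum_{|\alpha|<\rho}\frac1{\alpha!}T_{\partial_\xi^\alpha a\,D_x^\alpha a'}\qquad\text{and}\qquad T_a^*-\sum_{|\alpha|<\rho}\frac1{\alpha!}T_{\partial_\xi^\alpha D_x^\alpha\bar a}
\]
are of order $\mu+\mu'-\rho$ and $\mu-\rho$ respectively. Our sign convention is $\{a,a'\}=\partial_\xi a\cdot\partial_xa'-\partial_xa\cdot\partial_\xi a'$.

\item[(A3)] (G\aa rding's inequality.) If $a\in\Gamma^0_{1/2}$ and $a\ge2c_0>0$, then
\[
\Re(T_ay,y)\ge c_0\|y\|^2-C\|y\|\,\|y\|_{H^{-1/2}}.
\]
This follows from (A2) applied to $\sqrt{a-c_0}$.

\item[(A4)] (Bony's decomposition.) If $u\in H^\mu$ and $w\in H^{\mu'}$ with $\mu+\mu'>0$, then $uw-T_uw-T_wu\in H^{\mu+\mu'-d/2}$. Together with (A1), this gives, for $s>2+d/2$,
\begin{equation}\label{eq:product}
\|uw-T_uw\|_{H^{\mu+1}}\le C\|u\|_{H^{s-1}}\|w\|_{H^\mu},\qquad0\le\mu\le s-2 .
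\end{equation}
\end{enumerate}

\end{document}
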